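\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\newcommand{\f}{\mathbf f}
\newcommand{\Sw}{\mathsf S}
\newcommand{\per}{\mathrm{per}}

\title[Diatomic FPUT solitary waves]{Solitary waves and the size of the ripple in diatomic Fermi-Pasta-Ulam-Tsingou lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faver and Wright showed that diatomic Fermi-Pasta-Ulam-Tsingou (FPUT) lattices carry slightly supersonic nanopterons, that is, solitary waves accompanied by a very small periodic ripple. They asked whether the ripple is really there and whether truly localized waves exist. We prove that for every mass ratio there are exponentially localized solitary waves at a sequence of speeds decreasing to the speed of sound. We also find the asymptotic size of the nanopteron's ripple, and show that it is nonzero for all mass ratios outside a discrete set. That set is not empty, and near one of its points there are one-humped solitary waves at every sufficiently small supersonic speed.
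\end{abstract}

\maketitle

A diatomic FPUT lattice is a chain of particles of two alternating masses, joined by identical nonlinear springs. In the nondimensional variables of \cite{FW} the displacements $x_j$ obey
\[
m_j\ddot x_j=r_j+r_j^2-r_{j-1}-r_{j-1}^2,\qquad r_j:=x_{j+1}-x_j,
\]
where $m_j=1$ for odd $j$, $m_j=1/w$ for even $j$, and $w>1$ is the mass ratio. A traveling wave has $r_j=p_1(j-ct)$ for odd $j$ and $r_j=p_2(j-ct)$ for even $j$. Its profile $p=(p_1,p_2)$ solves
\begin{equation}\label{tw}
\begin{aligned}
c^2p_1''(x)&=w\,(p_2+p_2^2)(x+1)+(p_2+p_2^2)(x-1)-(1+w)(p_1+p_1^2)(x),\\
c^2p_2''(x)&=(p_1+p_1^2)(x+1)+w\,(p_1+p_1^2)(x-1)-(1+w)(p_2+p_2^2)(x).
\end{aligned}
\end{equation}
A \emph{solitary wave} is a nonzero solution that tends to zero as $x\to\pm\infty$. We take
\[
c^2=c_w^2+\ep^2,\qquad c_w^2:=\frac{2w}{1+w},\qquad 0<\ep\ll1,
\]
where $c_w$ is the speed of sound. Two more constants will appear throughout: the dispersion coefficient $\alpha_w:=c_w^2(1-w+w^2)/(3(1+w)^2)$, and the wavenumber $k_*$ of the optical wave with phase speed $c_w$. The latter is the positive root of $k^2-\sin^2k=wk^4/(1+w)^2$.

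When the masses are equal, solitary waves exist at all slightly supersonic speeds \cite{FP}. For $w>1$, Faver and Wright \cite{FW} constructed nanopterons, which consist of a $\sech^2$ core and a periodic ripple whose amplitude is $O(\ep^n)$ for every $n$. They conjectured that this ripple is nonzero, at least for almost all speeds, and they expected that there are no localized long waves. Faver and Hupkes \cite{FH}, using Lombardi's methods \cite{L}, and Deng and Sun \cite{DS} later built nanopterons with exponentially small nonzero ripples. In those constructions a nonzero amplitude is chosen in advance, so they give no lower bound on the ripple of \cite{FW} and do not decide whether solitary waves exist. These questions are raised in \cite[Question 1]{FH}, and the existence question is still listed as open in \cite{F}. Numerical and formal work \cite{VSWP,LP,FH2} points to solitary waves at special mass ratios. For the related problems of water waves with small surface tension and the fifth order KdV equation, the known results are nonexistence theorems \cite{S,AM}.

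Our first result answers the existence question for every mass ratio. By a \emph{hump} of a solitary wave we mean a local maximum of its envelope $u$, defined in \eqref{env}. We will see that $p_1$ and $p_2$ both equal $u(1+O(\ep))$ pointwise.

\begin{theorem}\label{T1}
For every $w>1$ there is $\ep_0>0$ such that the following hold.
\begin{enumerate}[(i)]
\item For each $\ep\in(0,\ep_0)$ there is at most one solitary wave, up to translation. No smallness is assumed. If the wave exists, it is positive, of size $O(\ep^2)$ and exponentially localized, and a translate satisfies $p_1(x)=p_2(-x)$.
\item There is a sequence $\ep_n\to0^+$ for which the solitary wave exists. It has one or two humps.
\end{enumerate}
\end{theorem}

The second result determines the ripple. Let $\mathcal A_\ep$ be the supremum norm of the periodic part of the nanopteron of \cite{FW}. The properties of that wave which we use are listed in Section \ref{ripple}.

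\begin{theorem}\label{T2}
There is a real analytic function $\Theta$ on $[1,\infty)$, defined in \eqref{Theta}, with $\Theta(1)=0$ and $\Theta'(1)>0$. In particular $\mathcal Z:=\{w>1:\Theta(w)=0\}$ has finitely many points in each bounded interval.
\begin{enumerate}[(i)]
\item For every $w>1$, with an explicit constant $C_w>0$,
\[
\mathcal A_\ep=\big(C_w|\Theta(w)|+o(1)\big)\,\ep^{-1}\exp\big(-\pi k_*\sqrt{\alpha_w}/\ep\big)\qquad\text{as }\ep\to0^+.
\]
\item If $w\notin\mathcal Z$, then for all small $\ep$ the ripple is nonzero and there is no one-humped solitary wave. The waves in Theorem \ref{T1}(ii) can be chosen with $\ep_n^2\sim\alpha_wk_*^2/n$, and their two humps are a distance $\sim2\pi\alpha_wk_*/\ep_n^2$ apart.
\end{enumerate}
\end{theorem}

The exceptional set cannot be removed.

\begin{theorem}\label{T3}
We have $\Theta(4)<0$, so $\Theta$ changes sign at some $w_1\in(1,4)$. For every small $\ep$ there is a mass ratio $w(\ep)$, with $w(\ep)\to w_1$ as $\ep\to0^+$, at which the lattice has a one-humped solitary wave with $c^2=c_{w(\ep)}^2+\ep^2$.
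\end{theorem}

The inequality $\Theta(4)<0$ rests on a finite calculation, displayed in Table \ref{tab}, followed by an induction. Theorems \ref{T1} and \ref{T2} do not use it.

Theorem \ref{T1} comes from a sign. The optical mode enters a conserved quantity positively, and this traps the unstable orbit of the origin inside the KdV loop. If the first hump emits a ripple, a second hump must follow, and for suitable speeds it absorbs the ripple exactly. This mechanism is known for Hamiltonian saddle-centers. Mielke, Holmes and O'Reilly \cite{MHO} use it near a given homoclinic loop, and J\'ez\'equel, Bernard and Lombardi \cite{JBL} use it to find connections to periodic orbits. Gelfreich and Lerman \cite{GL} predict such sequences of parameters for generic reversible Hamiltonian $0^2i\omega$ resonances, and Baldom\'a, Giralt and Guardia \cite{BGG} establish one in the three body problem. Our argument needs no information about the size of the splitting, which is why it covers every $w$.

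For Theorem \ref{T2} we cannot use the analytic theory of \cite{L,GL} on the center manifold, which need not be analytic. We work in Fourier space instead, and make rigorous for this lattice the formal wavenumber method of Akylas and Yang \cite{AY}.

The paper is organized as follows.
\begin{itemize}
\item Section \ref{eqs} decomposes the linear part of \eqref{tw}.
\item Section \ref{red} reduces the problem to a four dimensional ODE with a first integral.
\item Sections \ref{orbit} and \ref{twohump} follow the unstable orbit and prove Theorem \ref{T1}.
\item Section \ref{inner} defines $\Theta$, and Section \ref{split} shows that it governs the splitting of the KdV loop.
\item Section \ref{ripple} relates the splitting to the ripple.
\item Section \ref{sign} determines the sign of $\Theta$ near $w=1$ and at $w=4$, and completes the proofs.
\item Section \ref{end} lists what remains open.
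\end{itemize}

\section{The traveling wave equations}\label{eqs}

Products of vectors are taken componentwise, $|\cdot|$ is the maximum norm, $\one=(1,1)^T$, $\Pi=\frac12\one\one^T$, and $\Sw$ swaps the two components. We put $\hat g(k)=\frac1{2\pi}\int ge^{-ikx}dx$, so that $\widehat{gh}=\hat g*\hat h$. Constants are independent of $\ep$ and, except in Section \ref{ripple}, locally uniform in $w$.

Equation \eqref{tw} reads $c^2p''+L(p+p^2)=0$, where $L$ has the symbol
\[
\tilde L(k)=\begin{pmatrix}1+w&-\beta(k)\\-\beta(-k)&1+w\end{pmatrix},\qquad\beta(k)=we^{ik}+e^{-ik}.
\]
Its eigenvalues are $\lambda_\pm=1+w\pm\sqrt{(1+w)^2-4w\sin^2k}$. Since $|\lambda_\pm'|\le2c_w^2|\sin k|$, both functions $c^2k^2-\lambda_\pm$ have positive derivative for $k>0$. So $c^2k^2>\lambda_-$ for $k\ne0$, and $c^2k^2=\lambda_+$ has a single positive root $k_c\le k_*$, which is simple.

Because $\lambda_-=c_w^2k^2-\alpha_wk^4+\cdots$, we may replace $\ep$ by the decay rate $q>0$ defined by $c^2q^2=-\lambda_-(iq)$. Then
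\begin{equation}\label{qep}
\ep^2=\alpha_wq^2+O(q^4),\qquad k_c=k_*+O(q^2).
\end{equation}
From now on $q$ is small, and a subscript $*$ denotes a value at $q=0$.

It is convenient to replace $(p_1(x),p_2(x))$ by $(p_1(x-\theta),p_2(x+\theta))$, where $e^{4q\theta}=\beta(-iq)/\beta(iq)$. This leaves the nonlinearity alone and multiplies $\beta(k)$ by $e^{-2i\theta k}$. The new symbol, still called $\tilde L$, has $\one$ as its $\lambda_-$ eigenvector at $k=\pm iq$. The shift $\theta$ is analytic in $q^2$, and $\theta_*=\frac12-b$ with $b:=1/(1+w)$.

Let $m(k):=(c^2k^2-\tilde L(k))^{-1}\tilde L(k)$ and $\vartheta:=\arg(w+e^{-2ik_c})\in(-\frac\pi2,\frac\pi2)$. Define a $\lambda_+$ eigenvector $\f=(f,\bar f)^T$ of $\tilde L(k_c)$ by
\begin{equation}\label{f}
f=-i|f|\,e^{i(\vartheta+(1-2\theta)k_c)/2},\qquad 2|f|^2=\frac{\lambda_+(k_c)}{2c^2k_c-\lambda_+'(k_c)}.
\end{equation}

\begin{lemma}\label{symbol}
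There are $\gamma>0$ and $\kappa=c_w^2/\alpha_w+O(q^2)$ such that
\begin{equation}\label{m}
m(k)=\frac{\kappa\Pi}{k^2+q^2}+\frac{\f\f^*}{k-k_c}-\frac{\bar\f\f^T}{k+k_c}+\tilde K(k),
\end{equation}
with $\tilde K$ analytic for $|\Im k|\le4\gamma$. All terms depend analytically on $(q^2,w)$. The function $\tilde K$ is the symbol of convolution with a real kernel $K$ such that
\[
|K(x)|\le Ce^{-3\gamma|x|},\qquad K(-x)=K(x)^T=\Sw K(x)\Sw.
\]
Moreover $K'$ is the sum of an antisymmetric matrix times $\delta_0$ and a function $K_1$ with $e^{3\gamma|x|}K_1$ bounded in $L^2$.
\end{lemma}

\begin{proof}
We have
\[
m=\frac{c^2\tilde L-4wk^{-2}\sin^2k\;I}{c^4k^2-2(1+w)c^2+4wk^{-2}\sin^2k}.
\]
At $q=0$ the real zeros of the denominator are a double zero at $0$ and simple zeros at $\pm k_*$. So in a thin strip the only poles are $\pm iq$ and $\pm k_c$. Near them $m$ is the sum of $\lambda_\pm/(c^2k^2-\lambda_\pm)$ times the spectral projections of $\tilde L$, and this gives the principal parts in \eqref{m}. Analyticity of $\tilde K$ in $(k,q^2,w)$ follows by Weierstrass division.

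Since $m=O(k^{-2})$ in the strip, $\tilde K$ is a constant matrix over $k$, up to $O(k^{-2})$. Moving the Fourier inversion contour gives the bounds on $K$ and $K'$. The symmetries follow from $\tilde L(-k)=\tilde L(k)^T=\Sw\tilde L(k)\Sw=\overline{\tilde L(k)}$ for real $k$.
\end{proof}

The lemma also holds near $w=1$, where $k_*=2\cos(k_*/2)<3/2$ and so $\beta(k_*)\ne0$.

\section{Reduction to an ordinary differential equation}\label{red}

The decomposition \eqref{m} suggests the following system for $p$ and $Y=(u,v,z)\in\R^2\times\C$:
\begin{equation}\label{sys}
\begin{gathered}
p=u\one+2\Re(z\f)+K*N,\qquad N=p^2,\\
u'=v,\qquad v'=q^2u-\tfrac\kappa2(N_1+N_2),\qquad z'=ik_cz+i\f^*N.
\end{gathered}
\end{equation}
Bounded solutions of \eqref{sys} solve \eqref{tw}. To see this, apply $c^2\partial_x^2+L$ to the first line and use that $(c^2k^2-\tilde L(k))\f$ is divisible by $k-k_c$. Here is the converse.

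\begin{lemma}\label{converse}
Let $p$ be a bounded solution of \eqref{tw}. Suppose that $p\to0$ at $\pm\infty$, or that $\hat p=m\widehat{p^2}$ near $k=0$. Then there is a unique bounded $Y$ solving \eqref{sys}, and
\begin{equation}\label{env}
u=\frac\kappa{4q}\,e^{-q|\cdot|}*(p_1^2+p_2^2).
\end{equation}
If $p\to0$ at $\pm\infty$, then $Y\to0$ at $\pm\infty$ and $|Y|+|p|\le Cq^2$.
\end{lemma}

\begin{proof}
Define $u$ by \eqref{env} and let $z$ be any solution of its equation. Then $p-u\one-2\Re(z\f)-K*N$ is a tempered solution of $c^2g''+Lg=0$. So it is a polynomial plus $2\Re(z_0e^{ik_cx}\f)$, and we absorb the second term into $z$. With $\ell=\pi/k_c$ we have
\begin{equation}\label{turn}
|z(x+\ell)+z(x)|+|z(x+\ell/2)-iz(x)|\le C\int_x^{x+\ell}|p|^2.
\end{equation}
If $\hat p=m\widehat{p^2}$ near $0$, the polynomial vanishes. If $p\to0$, add the values at $x$ and $x+\ell$ and use \eqref{turn} to reach the same conclusion. The second term in \eqref{turn} lets us recover $z$ from $\Re(z\f)$. Hence $z$ is bounded, is unique, and tends to zero when $p$ does.

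For the last bound, fix $x$. By \eqref{env} we have $|u'|\le qu$ and
\[
\int_{|y-x|\le2/q}|p|^2\,dy\le Cqu(x),\qquad|K*N|\le Cqu.
\]
So for $|y-x|\le1/q$ we have $u(y)\ge u(x)/e$ and, by \eqref{turn},
\[
p(y)+p(y+\ell)=2u(y)\one+O(qu(x)).
\]
Squaring and integrating over these $y$ gives $u(x)^2/q\le Cqu(x)$, that is, $u\le Cq^2$. On the same interval $e^{-ik_cy}z(y)$ then varies by $O(q^3)$, and $\int|\Re(z\f)|^2\le Cq^3$. Therefore $|z|\le Cq^2$.
\end{proof}

The next lemma is a center manifold reduction in the style of Faye and Scheel \cite{FS}. Lipschitz regularity is all we need.

\begin{lemma}\label{cm}
There are $\eta>0$, independent of $q$, and a map $h:\R^2\times\C\to\R^2$, continuous in $(Y,q,w)$, with
\begin{equation}\label{h}
h(0)=0,\qquad|h(Y)-h(\tilde Y)|\le C(|Y|+|\tilde Y|)|Y-\tilde Y|,
\end{equation}
such that the following hold.
\begin{enumerate}[(i)]
\item The solutions of \eqref{sys} on $\R$ with $|Y|+|p|\le\eta$ are exactly the solutions, obeying the same bound, of the ODE obtained by replacing $K*N$ with $h(Y)$. Two of them satisfy $|p(x)-\tilde p(x)|\le Ce^{\gamma|x|}|Y(0)-\tilde Y(0)|$.
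\item The ODE is reversible under $\mathcal R(u,v,z)=(u,-v,\bar z)$. This corresponds to $p(x)\mapsto\Sw p(-x)$.
\item Near $Y=0$ the ODE has a first integral
\[
H=\frac{v^2-q^2u^2}\kappa+k_c|z|^2+\frac23u^3+O\big(u^2|z|+|z|^3+|Y|^4\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $N=p^2$ by $N=\nabla V(p)$, where $V(p)=V_0(p_1)+V_0(p_2)$. Here $V_0(s)=s^3/3$ for $|s|\le\eta$, $V_0'$ is bounded, and $|V_0''(s)|\le C\min(|s|,\eta)$. Given $Y(0)$, variation of constants expresses $Y$ in terms of $N$, and the linear flow is $O(e^{\gamma|x|/2})$. For small $\eta$ the first line of \eqref{sys} is therefore a contraction for $p$ in the norm $\sup e^{-\gamma|x|}|p|$. Its fixed point is Lipschitz in $Y(0)$ and continuous in the parameters. Put $h(Y(0)):=(K*N)(0)$. Then \eqref{h} follows from the decay of $K$. Uniqueness and translation invariance give $(K*N)(x)=h(Y(x))$, and with it (i). Uniqueness also gives (ii).

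For (iii), differentiate $V(p)$ and use $\f^*N=-iz'-k_cz$. The result is
\[
\Big(\frac{v^2-q^2u^2}\kappa+k_c|z|^2+V(p)\Big)'=N\cdot(K'*N).
\]
Let $g_y(x)=N(x)\cdot K_1(y)N(x-y)$. Since $K_1(-y)=-K_1(y)^T$ and the $\delta_0$ term is antisymmetric, the right side equals
\[
\int_0^\infty\big(g_y(x)-g_y(x+y)\big)dy=-Q'(x),\qquad Q(x):=\int_0^\infty\!\!\int_x^{x+y}g_y(t)\,dt\,dy.
\]
The quantity $Q(x)$ is a function of $Y(x)$. It is $O(|Y(x)|^4)$ because $|p(t)|\le Ce^{\gamma|t-x|}|Y(x)|$. Adding $Q$ and expanding $V(p)$ gives $H$.
\end{proof}

\section{The unstable orbit}\label{orbit}

Fix a small $\eta_1>0$. If $H=0$, $u\ge0$ and $|Y|\le\eta_1$, the error terms in $H$ can be absorbed, and we get $v^2+|z|^2+u^3\le Cq^2u^2$. Hence
\begin{equation}\label{trap}
u\le Cq^2,\qquad|v|+|z|\le Cqu.
\end{equation}
An orbit in $\mathcal M:=\{H=0,\ u>0,\ |Y|\le\eta_1\}$ can thus reach neither $|Y|=\eta_1$ nor $u=0$, since the latter forces $Y=0$. So $\mathcal M$ is invariant, and each of its orbits is an exact traveling wave with $p=u(\one+O(q))$. In the variables $X=qx$ and $u=q^2U(X)/\kappa$, orbits in $\mathcal M$ satisfy
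\begin{equation}\label{U}
U_{XX}=U-U^2(1+O(q)),\qquad|U_X|\le CU,\qquad0<U\le C.
\end{equation}
Let $U_0=\frac32\sech^2(X/2)$ and $\phi(x)=q^2U_0(qx)/\kappa$. This is the KdV profile.

\begin{lemma}\label{unst}
Up to translation, exactly one orbit $Y^u$ in $\mathcal M$ tends to zero as $x\to-\infty$. Its component $v^u$ has a first zero, which we place at $x=0$. Then $Y^u(0)$ is continuous in $(q,w)$, and for $x\le0$
\begin{equation}\label{outer}
|z^u|\le C(u^u)^2,\qquad|p^u-\phi\one|\le Cq^4e^{qx}.
\end{equation}
\end{lemma}

\begin{proof}
The usual contraction for the unstable manifold, in the norm $\sup_{x\le0}e^{-qx}|Y|$, gives a unique orbit asymptotic to $\nu e^{qx}(1,q,0)$ for each small $\nu>0$. It depends continuously on the parameters and lies in $\mathcal M$.

Conversely, take an orbit in $\mathcal M$ that tends to zero at $-\infty$. By \eqref{U}, $U$ is convex and increasing near $-\infty$. As long as $U_X>0$, integration gives
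\[
U_X^2=U^2-\tfrac23U^3(1+O(q)).
\]
So $e^{-X}U$ has a positive limit at $-\infty$, and the orbit is a translate of the one above. The same identity shows that $U_X$ has a first zero, where $U=\frac32+O(q)$ and $U_{XX}<0$. It also shows that $U\asymp e^X$ for $X\le0$. The zero is transversal, so it depends continuously on the parameters.

Next,
\[
z(x)=i\int_{-\infty}^xe^{ik_c(x-y)}\f^*N\,dy,\qquad N=u^2(\one+O(q)).
\]
The error term contributes $O(u^2)$, and so does the main term after an integration by parts. Hence $p=u\one+O(u^2)$ for $x\le0$. This improves our equations to
\[
U_{XX}=U-U^2+O(q^2U^3),\qquad U_X^2=U^2-\tfrac23U^3+O(q^2U^4).
\]
In particular $U(0)=\frac32+O(q^2)$. Apply Gronwall's inequality to the first equation on $[-1,0]$, and separate variables in the second on $(-\infty,-1]$. This gives $|U-U_0|\le Cq^2e^X$.
\end{proof}

Define the \emph{splitting}
\[
\sigma=\sigma(q,w):=\Im z^u(0),
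\]
and let $Y^s(x)=\mathcal RY^u(-x)$ be the reflected orbit. If $\sigma=0$, then $Y^u=Y^s$, and this is a one-humped solitary wave.

\begin{proof}[Proof of Theorem \ref{T1}(i)]
By Lemmas \ref{converse} and \ref{cm}, a solitary wave is an orbit in $\mathcal M$ that tends to zero at $-\infty$. So it is a translate of $Y^u$. Its reflection is also a solitary wave, hence a translate of the same orbit. The wave is therefore symmetric about some point, and the other claims follow from \eqref{trap} and \eqref{outer}.
\end{proof}

If the wave has only one hump, its center of symmetry must be $x=0$. Thus
\begin{equation}\label{onehump}
\text{a one-humped solitary wave exists if and only if }\sigma=0.
\end{equation}

\section{Solitary waves for every mass ratio}\label{twohump}

\begin{proposition}\label{return}
Suppose that $\sigma\ne0$. Then $v^u$ has a first positive zero $x_1$, which depends continuously on $q$. As $q\to0$ through such values, $qx_1\to\infty$ and
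\[
z^u(x_1)=2i\sigma e^{ik_cx_1}(1+o(1)),\qquad|\sigma|\asymp q^3e^{-qx_1}.
\]
\end{proposition}

\begin{proof}
Let $X_1=qx_1\in(0,\infty]$ be the first positive zero of $U_X$. By \eqref{U}, $U\to U_0$ in $C^2$ on bounded intervals as $q\to0$, so $X_1\to\infty$. On $[0,X_1)$ the function $W=U-U_X$ satisfies $U\le W\le CU$ and $W_X/W=-1+O(U)$. Once $U$ is small, $W$ therefore decays exponentially. Hence $\int_0^{X_1}U\le C$, and so
\[
U\asymp e^{-X}\quad\text{on }[0,X_1).
\]
If $X_1=\infty$, we have a one-humped solitary wave, contrary to \eqref{onehump}. So $X_1$ is finite. Since $U_{XX}(X_1)>0$, it is continuous in $q$. At $x_1$ we have $v=0$ and $u=o(q^2)$. So $H=0$ and \eqref{outer} give
\begin{equation}\label{zend}
|z^u(x_1)|\asymp qu^u(x_1)\asymp q^3e^{-X_1},\qquad|z^s(x_1)|\le Cq^4e^{-2X_1}=o(|z^u(x_1)|).
\end{equation}

Now compare the two orbits on $[0,X_1]$, where both are $O(q^2e^{-X})$. Put
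\[
y=u^u-u^s,\quad\zeta=z^u-z^s,\quad y_\pm=y\pm y_X,\quad D=|y_+|+|y_-|,\quad Z=\max_{[0,X_1]}|\zeta|.
\]
Then $D(0)=0$ and $\zeta(0)=2i\sigma$. By \eqref{h},
\[
(y_\pm)_X=\pm y_\pm+O\big(e^{-X}(D+Z)\big),\qquad(e^{-ik_cx}\zeta)_X=O\big(qe^{-X}(D+Z)\big).
\]
Gronwall's inequality gives $D\le CZe^X$. So the error terms in the equations for $y_\pm$ are $O(Z)$. By \eqref{zend}, $|y_+(X_1)|\le Cq^2e^{-X_1}\le CZ/q$. Integrating $y_-$ forward from $0$ and $y_+$ backward from $X_1$ yields
\[
D\le CZ\big(1+q^{-1}e^{X-X_1}\big).
\]
The total variation of $e^{-ik_cx}\zeta$ on $[0,X_1]$ is thus at most $CZ(q+X_1e^{-X_1})=o(Z)$. Hence $\zeta(x_1)=2i\sigma e^{ik_cx_1}(1+o(1))$, and \eqref{zend} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
If $\sigma$ vanishes along a sequence $q\to0$, we are done by \eqref{onehump}. Otherwise $\sigma$ has a fixed sign for small $q$. Then $k_cx_1$ is a continuous function of $q$ that tends to infinity as $q\to0$, and
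\[
\Im z^u(x_1)=2\sigma\big(\cos(k_cx_1)+o(1)\big).
\]
For each large $n$, the intermediate value theorem gives $q_n$ with
\begin{equation}\label{quant}
\Im z^u(x_1)=0,\qquad n\pi\le k_cx_1\le(n+1)\pi,
\end{equation}
and $q_n\to0$. At $q=q_n$ the point $Y^u(x_1)$ is fixed by $\mathcal R$, so the orbit is symmetric about $x_1$. It is a solitary wave with humps at $0$ and $2x_1$.
\end{proof}

\section{The inner equation}\label{inner}

Let $r_*=6/\kappa_*$ and $(\Phi\circ\Psi)(k)=\int_0^k\Phi(l)\Psi(k-l)\,dl$. For $k\gg q$ we have $\hat\phi(k)\approx r_*ke^{-\pi k/q}$. We will show that, below $k_c$, the Fourier transform of the wave is close to $\Phi(k)e^{-\pi k/q}$, where
\begin{equation}\label{Phi}
\Phi=m_*\,(\Phi\circ\Phi)\quad\text{on }(0,k_*),\qquad\Phi(k)=r_*k\one+O(k^3)\quad\text{as }k\to0.
\end{equation}
The estimates use the weight
\[
\omega_q(k)=\frac{k(k+q)^{3/2}e^{Mk}}{k_*-k}.
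\]

\begin{lemma}\label{volt}
Suppose that $|\Phi(k)|\le r_*k+C_0k^3/(k_*-k)$ on $[0,k_*)$. For all large $K_0$ and $M$, all small $q\ge0$, and $K_0q<k<k_c-q$,
\[
2\|m\|\,(|\Phi|\circ\omega_q)\le\tfrac45\omega_q,\qquad\|m\|\,(\omega_q\circ\omega_q)\le C\omega_q,
\]
with $C$ independent of $K_0$ and $M$.
\end{lemma}

\begin{proof}
In this range $\|m\|\le\kappa k^{-2}+C/(k_*-k)$, and $\kappa r_*=6+O(q^2)$. Fix a small $k_1>0$. For $k\le k_1$ we use the monotonicity of $e^{Mk}/(k_*-k)$ and
\[
\int_0^k(k-l)(l+q)^{5/2}dl\le\tfrac4{63}(k+q)^{9/2}.
\]
They bound the first left side by $\frac{48}{63}(1+O(k_1+K_0^{-1}))\,\omega_q$, and $\frac{48}{63}<\frac45$. For $k\ge k_1$ we use
\begin{equation}\label{cross}
\frac{k-l}{k_*-l}\cdot\frac l{k_*-k+l}\le1\qquad(0\le l\le k\le k_*).
\end{equation}
This gives $|\Phi|\circ\omega_q\le Ce^{Mk}/M$, which suffices for large $M$. Finally, \eqref{cross} gives $\omega_q\circ\omega_q\le Ck^6e^{Mk}$, and this proves the second bound.
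\end{proof}

\begin{proposition}\label{innerprop}
For $w\ge1$, problem \eqref{Phi} has a unique continuous solution. It satisfies $\Phi_2=\bar\Phi_1$ and $|\Phi-r_*k\one|\le Ck^3/(k_*-k)$. The \emph{Stokes constant}
\begin{equation}\label{Theta}
\Theta(w):=\pi\,\f_*^*\,(\Phi\circ\Phi)(k_*)
\end{equation}
is real and analytic in $w$, and $(k-k_*)\Phi(k)\to\Theta\f_*/\pi$ as $k\to k_*$.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi^0+D$ with $\Phi^0=r_*k\one$. Since $\kappa_*r_*=6$, we have $m_*(\Phi^0\circ\Phi^0)-\Phi^0=O(k^3/(k_*-k))$. This term is $O(M^{-1/2})$ in the norm $\sup|D|/\omega_0$. By Lemma \ref{volt} with $q=0$, the equation for $D$ is a contraction on a small ball when $M$ is large.

On a short interval $[0,k_1]$ the same map is a contraction on a ball in the norm $\sup|D|/k^3$, because its linear part has norm $\frac{12}{20}+O(k_1^2)$ there. So $D=O(k^3)$. On any $[0,k']$ with $k'<k_*$, every solution of \eqref{Phi} lies in the small ball once $M$ is large. This gives uniqueness, and uniqueness gives $\Phi_2=\bar\Phi_1$.

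By \eqref{cross}, $\Phi\circ\Phi$ is continuous on $[0,k_*]$. The limit at $k_*$ then follows from \eqref{m}. After the substitution $k=k_*(w)\tau$, the contraction is holomorphic in $w$, with the same estimates, in a complex neighborhood of any $w\ge1$. So $\Theta$ is analytic.
\end{proof}

\section{The size of the splitting}\label{split}

\begin{proposition}\label{main}
Let $\delta=e^{-\pi k_c/q}$. Then $\sigma=(\Theta(w)+o(1))\,\delta$ as $q\to0$, locally uniformly in $w>1$.
\end{proposition}

The proof occupies this section. We write the Fourier transform of the wave as a part $\psi$, which obeys sharp weighted bounds by construction, plus a remainder, and we show that the remainder is exponentially small.

\subsection{The glued wave}
Let $P=p^u$ for $x<0$ and $P=p^s$ for $x>0$, and glue $Y^u$ and $Y^s$ in the same way. By \eqref{outer},
\begin{equation}\label{P}
|P-\phi\one|\le Cq^4e^{-q|x|},\qquad\hat\phi(k)=\frac{6k}{\kappa s(k)},\qquad s(k):=2\sinh(\pi k/q).
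\end{equation}
The glued $u$ and $v$ are continuous, while $z$ jumps by $-2i\sigma$. Hence $(k-k_c)\hat z=\f^*\widehat{P^2}-\sigma/\pi$. Since $z$ is integrable,
\begin{equation}\label{sigma}
\sigma=\pi\,\f^*\widehat{P^2}(k_c).
\end{equation}
For $x<0$ the first line of \eqref{sys} holds for $P$ up to the error
\[
e(x)=\int_0^\infty K(x-y)\big((p^u)^2-(p^s)^2\big)(y)\,dy,
\]
and there is a symmetric formula for $x>0$. Lemma \ref{cm}(i) gives $|e(x)|\le Cq^2|\sigma|e^{-3\gamma|x|}$. Thus
\begin{equation}\label{Phat}
\hat P=m\,(\hat P*\hat P)-\frac\sigma\pi\Big(\frac\f{k-k_c}-\frac{\bar\f}{k+k_c}\Big)+\hat e.
\end{equation}

This identity is of no use very near $k_c$, but $\hat P$ cannot concentrate there. Let $\chi(k)=e^{-(k-k_c)^2/q^2}$ and $J=\{|k-k_c|<\varsigma q^2\}$. The inverse transform of $\chi\hat P$ is $O(q^2e^{-q|x|})$. Splitting its $L^1$ norm at $|x|=\pi k_c/q^2$ gives
\[
\|\chi\hat P\|_\infty\le Cq^{-1}\|\chi\hat P\|_2+C\delta.
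\]
We can therefore fix $\varsigma>0$ so small that $\|\chi\hat P\|_{L^2(J)}\le\frac12\|\chi\hat P\|_2+\delta$. Then
\begin{equation}\label{gap}
\|\chi\hat P\|_{L^2(J)}\le\|\chi\hat P\|_{L^2(\R\setminus J)}+2\delta.
\end{equation}

\subsection{The comparison function}
We choose large constants $K_0$, $M$, $\Lambda$, in that order, and then take $q$ small. The constants $C$ do not depend on these three.

Put $k^\flat=k_c-q$. For $0\le k\le k^\flat$, let each component of $\Psi(k)$ be the point nearest to the corresponding component of $s(k)\hat P(k)$ in the closed disc of radius $\Lambda q^{1/2}\omega_q(k)$ about that component of $\Phi(k)$. Let $\Phi^\flat=\Phi$ on $[0,k^\flat]$. Extend $\Psi$ and $\Phi^\flat$ by zero for $k>k^\flat$, and to $k<0$ by the rule $\Psi(-k)=-\overline{\Psi(k)}$. Define
\[
D=\Psi-\Phi^\flat,\qquad\psi=\Psi/s,\qquad g=\hat P-\psi.
\]
For small $q$ we have $|\Psi(k)|\le C|k|/(k_*-|k|)$ on its support. Hence
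\begin{equation}\label{psi}
\|\psi\|_1\le Cq^2,\qquad\|\psi\|_2\le Cq^{3/2},\qquad|\psi|\le Cq^{-1}e^{-\pi|k|/q}.
\end{equation}
On $[0,K_0q]$, \eqref{P} shows that $|s\hat P-\Phi|\le C(K_0)q^2k$, while the radius of the disc is at least $\Lambda q^2k/k_*$. So for large $\Lambda$
\begin{equation}\label{low}
g=0\quad\text{on }[-K_0q,K_0q].
\end{equation}

\begin{lemma}\label{psilem}
We have
\begin{alignat}{2}
|s\,m\,(\psi*\psi)-\Phi|&\le\Lambda q^{1/2}\omega_q&\quad&\text{for }K_0q<k<k^\flat,\label{in}\\
|\psi*\psi|&\le C\delta&&\text{for }k\ge k^\flat.\label{out}
\end{alignat}
Moreover $\delta^{-1}(\psi*\psi)(k_c)\to(\Phi\circ\Phi)(k_*)$ as $q\to0$.
\end{lemma}

\begin{proof}
The addition formula gives
\[
\frac{s(k)}{s(l)s(k-l)}=\frac12\Big(\coth\frac{\pi l}q+\coth\frac{\pi(k-l)}q\Big).
\]
With $\Gamma(l)=\coth(\pi l/q)-\sgn l$, it follows that for $k>0$
\[
s\,(\psi*\psi)=\Psi\circ\Psi+\mathcal E[\Psi],\qquad\mathcal E[\Psi](k):=\int_\R\Gamma(l)\Psi(l)\Psi(k-l)\,dl.
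\]
The kernel $\Gamma$ is odd, $\int l\,\Gamma\,dl=q^2/6$, and $|l\,\Gamma(l)|\le Cqe^{-\pi|l|/q}$.

Let $q\le k\le k^\flat$. On the support of the integrand, replacing $k$ by $|k-l|$ increases $k$, $1/(k_*-k)$ and $\omega_q(k)$ by at most the factor $C(1+|l|/q)^4e^{M|l|}$. The kernel $\Gamma$ absorbs this factor when $q\le1/M$. Using Proposition \ref{innerprop} we obtain
\begin{gather*}
\Phi\circ\Phi=\tfrac16r_*^2k^3\one+O(k^5),\qquad
\mathcal E[\Phi^\flat]=\tfrac16r_*^2q^2k\one+O\Big(\frac{q^2k^3}{k_*-k}\Big),\\
\big|\mathcal E[\Psi]-\mathcal E[\Phi^\flat]\big|\le Cq^2\cdot\Lambda q^{1/2}\omega_q.
\end{gather*}
The two leading terms in the first line add up to $\frac16r_*^2k(k^2+q^2)\one$, which cancels the first denominator in \eqref{m}. The remaining terms of $m$ are $O(1/(k_*-k))$, and they differ from those of $m_*$ by $O(q^2/(k_*-k)^2)$. Since $\Phi=m_*(\Phi\circ\Phi)$, we find
\[
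\big|m\big(\Phi\circ\Phi+\mathcal E[\Phi^\flat]\big)-\Phi\big|\le\frac{Cq^2k}{(k_*-k)^2}\le Cq^{1/2}\omega_q.
\]
Now let $k>K_0q$, so that $q^2\|m\|\le C(K_0^{-2}+q)$. Apply Lemma \ref{volt} to $\Psi\circ\Psi-\Phi\circ\Phi=2\Phi\circ D+D\circ D$. Altogether, the left side of \eqref{in} is at most
\[
\Big(\frac45+\frac C\Lambda+C\Lambda q^{1/2}+CK_0^{-2}+Cq\Big)\Lambda q^{1/2}\omega_q.
\]
This proves \eqref{in}.

For $k\ge k^\flat$ we have $|\mathcal E[\Psi]|\le Cq$. On the support of the integrand of $\Psi\circ\Psi$, each factor in \eqref{cross} is at most $1+(k-k_*)_+/q$. So
\[
|\psi*\psi|\le C(1+|k-k_c|/q)^2e^{-\pi k/q},
\]
which gives \eqref{out}. At $k=k_c$ that integrand is bounded, and $\Psi\to\Phi$ locally uniformly on $[0,k_*)$. Dominated convergence gives the last claim.
\end{proof}

\subsection{The remainder}
Write $\hat P*\hat P=\psi*\psi+G$ with $G=(\hat P+\psi)*g$. We have $\|P\|_\infty\le Cq^2$ and $\|P\|_2\le Cq^{3/2}$. Together with \eqref{psi}, these give
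\begin{equation}\label{G}
\|G\|_2\le Cq^2\|g\|_2,\qquad\|G\|_\infty\le Cq^{3/2}\|g\|_2.
\end{equation}
Let $\Omega=\{|k|>K_0q\}\setminus(J\cup-J)$. For $K_0q<k<k^\flat$, \eqref{in} says that $s\,m(\psi*\psi)$ lies in the discs used to define $\Psi$. Since $\Psi$ is the nearest point to $s\hat P$,
\[
|g|\le|\hat P-m(\psi*\psi)|
\]
there. For $k>k^\flat$ we have $g=\hat P$, and we use \eqref{out}.

On the part of $\Omega$ where $|k|\le k_*/2$ we have $\|m\|\le C(K_0q)^{-2}$. On the rest of $\Omega$, the $L^2$ norm of $m$ is at most $C/q$. So \eqref{Phat} and \eqref{G} yield
\[
\|g\|_{L^2(\Omega)}\le C(K_0^{-2}+q^{1/2})\|g\|_2+Cq^{-1}(\delta+|\sigma|).
\]
On $J$ we have $g=\hat P$ and $\chi\ge\frac12$. On $-J$ we have $\chi\le\delta$. Also $\|\chi\psi\|_2\le C\delta/q$ by \eqref{psi}. Hence \eqref{gap} and \eqref{low} give
\[
\|g\|_2\le C\|g\|_{L^2(\Omega)}+C\delta/q.
\]
For large $K_0$ the last two displays imply $\|g\|_2\le C(\delta+|\sigma|)/q$. Now \eqref{sigma}, \eqref{G} and Lemma \ref{psilem} give
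\[
\sigma=(\Theta+o(1))\,\delta+O\big(q^{1/2}(\delta+|\sigma|)\big).
\]
This proves Proposition \ref{main}.\qed

\section{The ripple}\label{ripple}

Fix $w>1$. In our notation, \cite[Sections 4 and 6]{FW} provides for each small $q$ a solution $p^n$ and a periodic solution $p^\per$ of \eqref{tw} with the following properties.
\begin{enumerate}[(N1)]
\item Both are invariant under $p\mapsto\Sw p(-\,\cdot)$, and both satisfy $\hat p=m\widehat{p^2}$ near $k=0$. (The latter is the ``Friesecke-Pego cancelation'' of \cite{FW}.)
\item $|p^n-p^\per-\phi\one|\le Cq^3e^{-\nu q|x|}$ for some fixed $\nu\in(0,1)$.
\item $p^\per=2A\Re(\f e^{ik'x})+O(A^2/q^2)$ and $|k'-k_c|\le C|A|/q$, where $A\in\R$ is $O(q^j)$ for every $j$.
\end{enumerate}
The number $A$ is proportional to the amplitude $\ep^2a_\ep$ of \cite{FW}, and $\mathcal A_\ep=2|Af|(1+o(1))$. The next result holds for any family with these properties.

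\begin{proposition}\label{amp}
$\sigma=-12\kappa^{-1}|f|^2qA\,(1+O(q))$.
\end{proposition}

\begin{proof}
By Lemma \ref{converse}, the two waves give orbits $Y^n=O(q^2)$ and $Y^\per=O(A)$ of the ODE. Both are fixed by $\mathcal R$ at $x=0$. The argument with \eqref{turn} shows that $Y^n-Y^\per\to0$ at $-\infty$. On $x\le0$ put
\begin{gather*}
d=p^n-p^\per-p^u,\qquad y=u^n-u^\per-u^u,\qquad\zeta=z^n-z^\per-z^u,\\
\varrho=|A|+\sup_{x\le0}\big(|y|+|y'|/q+|\zeta|\big).
\end{gather*}
Then $y'(0)=0$, $\zeta(-\infty)=0$ and $\Im\zeta(0)=-\sigma$. By \eqref{h}, (N2) and \eqref{outer},
\[
d=y\one+2\Re(\zeta\f)+O(q^2\varrho),\qquad|d|\le Cq^3e^{\nu qx}.
\]
Therefore
\begin{align*}
\mathcal N:=(p^n)^2-(p^\per)^2-(p^u)^2&=2p^up^\per+(2p^u+2p^\per+d)d\\
&=2u^u(p^\per+d)+O(q^3\varrho\,e^{\nu qx}).
\end{align*}
From $\zeta'=ik_c\zeta+i\f^*\mathcal N$ we get $|\zeta|\le Cq\varrho$. The equation for $y$ then reads
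\[
y_{XX}-y+2U_0y=O(|A|+q\varrho).
\]
The bounded kernel of the operator on the left is spanned by the odd function $U_0'$, so the operator is invertible on bounded even functions. Hence $|y|+|y_X|\le C(|A|+q\varrho)$, and so $\varrho\le C|A|$.

Finally, $\zeta(0)=i\int_{-\infty}^0e^{-ik_cx}\f^*\mathcal N\,dx$. The terms containing $\zeta$ and the error terms contribute $O(q^2A)$. So do the terms containing $u^uy$ and $u^ue^{-ik'x}$, after one integration by parts. What remains is
\[
4i|f|^2A\int_{-\infty}^0u^ue^{i(k'-k_c)x}dx=12i\kappa^{-1}|f|^2qA\,(1+O(q)).\qedhere
\]
\end{proof}

\section{The sign of the Stokes constant}\label{sign}

Multiplication by $e^{iak}$ commutes with $\circ$, so we may shift the components of $\Phi$ as we please. Put $\Xi=R+iE:=e^{-ibk}\Phi_1$. Then \eqref{Phi} becomes
\begin{equation}\label{Xi}
c_w^2k^2\,\Xi=(1+w)F-(w+e^{-2ik})\bar F,\qquad F=\Xi+\Xi\circ\Xi.
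\end{equation}
By \eqref{f} and Proposition \ref{innerprop},
\begin{equation}\label{res}
\lim_{k\to k_*}(k_*-k)E(k)=\pi^{-1}|f_*|\cos(\vartheta_*/2)\,\Theta(w),
\end{equation}
and the factor in front of $\Theta$ is positive.

\subsection{Nearly equal masses}

\begin{lemma}\label{near1}
$\Theta(1)=0$ and $\Theta'(1)>0$.
\end{lemma}

\begin{proof}
Let $\mu=(w-1)/(w+1)$ and $\mathsf U+i\mathsf V=e^{ik/2}\Xi=e^{i\mu k/2}\Phi_1$. Put $F_1=\mathsf U+\mathsf U\circ\mathsf U-\mathsf V\circ\mathsf V$ and $F_2=\mathsf V+2\,\mathsf U\circ\mathsf V$. Equation \eqref{Xi} reads
\begin{align*}
\tfrac12(1-\mu^2)k^2\,\mathsf U&=(1-\cos k)F_1-\mu\sin k\,F_2,\\
\tfrac12(1-\mu^2)k^2\,\mathsf V&=(1+\cos k)F_2-\mu\sin k\,F_1.
\end{align*}
So $\mathsf U$ and $k_*$ are even in $\mu$, and $\mathsf V$ is odd. At $\mu=0$ we have $r_*=\frac12$, $k_*<\frac32$ and
\[
\mathsf U=\frac{\mathsf U\circ\mathsf U}{\Upsilon},\qquad\Upsilon(k):=\frac{k^2}{4\sin^2(k/2)}-1.
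\]
The Taylor coefficients of $\Upsilon$ are positive, and on $[0,\frac32]$
\[
\frac{k^2}{12}\le\Upsilon\le\frac{k^2}{12}+\frac{k^4}{240}+\frac{k^6}{5000}.
\]
It follows that the monotone map $\mathsf U\mapsto(\mathsf U\circ\mathsf U)/\Upsilon$ preserves the inequalities
\[
k/2-k^3/16\le\mathsf U\le k/2.
\]
Its iterates starting from $k/2$ converge to the solution, which therefore obeys these bounds. As $E=\cos(k/2)\mathsf V-\sin(k/2)\mathsf U$, \eqref{res} gives $\Theta(1)=0$.

The derivative $W=\partial_\mu\mathsf V|_{\mu=0}=k^2/4+O(k^3)$ solves
\[
aW=g-2\,\mathsf U\circ W,\qquad a:=1-\frac{k^2}{4\cos^2(k/2)},\qquad g:=\frac{k^2\mathsf U}{2\sin k}.
\]
On $[0,k_*]$ we have $a\ge1-k^2/k_*^2$ and $0.179k^2\le g\le0.38k^2$. If $W\ge0$ on $[0,k]$, then $W\le g/a$ there, and so
\[
2(\mathsf U\circ W)(k)\le0.38\int_0^k\frac{k^2l^2}{k+l}\,dl=0.38\big(\ln2-\tfrac12\big)k^4\le0.166k^2.
\]
By continuity, $aW\ge0.013k^2$ on all of $(0,k_*)$. Since $a(k_*)=0$, we get $\lim(k_*-k)W>0$. Now differentiate \eqref{res} in $\mu$.
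\end{proof}

\subsection{Mass ratio four}

\begin{lemma}\label{four}
$\Theta(4)<0$.
\end{lemma}

\begin{proof}
Here $b=\frac15$, $r_*=\frac{26}{25}$ and $k_*=2.398467\ldots$. Put $d=k^2-\sin^2k-b(1-b)k^4$. Solving \eqref{Xi} for $(R,E)$ gives
\begin{gather*}
\binom RE=\mathsf M(k)\binom{R\circ R-E\circ E}{2R\circ E},\\
\mathsf M=\frac1d\begin{pmatrix}(1-bk^2)\sin^2k&-bk^2\sin k\cos k\\-bk^2\sin k\cos k&(1+bk^2)\sin^2k-k^2\end{pmatrix}.
\end{gather*}
Let $\tau=k/k_*$ and $t=\tau^2$. We look for series
\[
k_*R=\sum_{j\ge0}\rho_j\tau^{2j+1},\qquad k_*E=\sum_{j\ge0}\varepsilon_j\tau^{2j+2},\qquad\rho_0=r_*k_*^2.
\]
Define symmetric matrices $M_l$ by $\diag(\tau,1)\,\mathsf M\,\diag(\tau,1)=\sum M_lt^l$, and let $B(n,n')=n!\,n'!/(n+n'+1)!$. The equation becomes
\begin{equation}\label{rec}
\binom{\rho_j}{\varepsilon_j}=\sum_{i=0}^jM_{j-i}\binom{\nu_i}{\xi_i},
\end{equation}
where
\begin{align*}
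\nu_j&=\sum_{i+l=j}\rho_i\rho_lB(2i+1,2l+1)-\sum_{i+l=j-1}\varepsilon_i\varepsilon_lB(2i+2,2l+2),\\
\xi_j&=2\sum_{i+l=j-1}\rho_i\varepsilon_lB(2i+1,2l+2).
\end{align*}
For $j\ge1$, $\rho_j$ occurs on the right of its own equation with coefficient $12/((2j+2)(2j+3))<1$. So \eqref{rec} determines all the coefficients.

We can write
\[
\sum M_lt^l=\frac{\mathsf A(t)}{(1-t)\mathsf D(t)},\qquad\mathsf D:=\frac d{k^2t(1-t)},
\]
with $\mathsf A$ and $\mathsf D$ entire in $t$. Put $M_\infty=\mathsf A(1)/\mathsf D(1)$ and $G_l=M_l-M_\infty$. The matrix $M_\infty$ has rank one, and
\[
M_\infty^{11}=-0.01892,\qquad M_\infty^{12}=0.15738,\qquad M_\infty^{22}=-1.30917.
\]
Ten steps of series division and of \eqref{rec} give Table \ref{tab}. The entries are accurate to one unit in the last place. The numbers $\rho_j,\varepsilon_j,\nu_j,\xi_j$ are rational multiples of powers of $k_*$, so they can also be checked in exact arithmetic.

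\begin{table}[ht]
\small
\[
\begin{array}{c|rrrr|rrr}
j&\rho_j&\varepsilon_j&\nu_j&\xi_j&G_j^{11}&G_j^{12}&G_j^{22}\\\hline
0&5.9827&-2.8699&5.9655&0&1.02180&-0.63846&0.53994\\
1&-21.0736&15.1717&-12.8823&-2.8616&-1.57871&0.97799&-0.56299\\
2&30.4898&-22.5111&12.6878&8.0672&0.74210&-0.31379&0.10487\\
3&-24.2115&15.6176&-7.4515&-8.1354&-0.09380&0.01218&0.00592\\
4&12.2308&-7.1472&2.9157&4.3261&-0.00804&0.00479&-0.00131\\
5&-4.2329&1.9729&-0.8120&-1.5198&0.00082&0.00026&-0.00028\\
6&1.0969&-0.6236&0.1697&0.3625&0.00027&-0.00008&0.00000\\
7&-0.1942&-0.0531&-0.0271&-0.0754&0.00001&-0.00002&0.00001\\
8&0.0470&-0.1412&0.0038&0.0051&-0.00001&0.00000&0.00000\\
9&0.0105&-0.1235&-0.0001&-0.0050&0.00000&0.00000&0.00000
\end{array}
\]
\caption{The first coefficients for $w=4$.}\label{tab}
\end{table}

\emph{The tail of $G$.} The entries of $G_l$ are at most $3\cdot10^{-5}$ in size for all $l\ge7$. Indeed, the coefficients of $\mathsf D$ are
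\[
\mathsf D_l=\sum_{i\ge l+2}\frac{2(-4k_*^2)^i}{(2i+2)!},\qquad\text{so that}\quad\mathsf D_0>0.997,\quad\sum_{l\ge1}|\mathsf D_l|<0.632.
\]
Compare coefficients of $t^l$, $l\ge10$, in
\[
\mathsf D\sum G_lt^l=\frac{\mathsf A-\mathsf DM_\infty}{1-t}.
\]
The right side is entire, and its coefficients are tails of sine and cosine series. They are smaller than $10^{-6}$. The terms containing $G_0,\dots,G_6$ total less than $2\cdot10^{-6}$. Since $0.632\cdot3+0.3<0.997\cdot3$, the claim follows by induction.

\emph{The tail of the solution.} We prove by induction that
\begin{equation}\label{ind}
|\rho_j|\le0.06\quad(j\ge8),\qquad-0.17\le\varepsilon_j\le-0.015\quad(j\ge7).
\end{equation}
The table covers $j\le9$. Let $j\ge10$ and assume \eqref{ind} for smaller indices. The equation for $\rho_j$ is an affine contraction. So it is enough to assume $|\rho_j|\le0.06$ on the right of \eqref{rec} and to deduce \eqref{ind} for the left.

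Let $n$ be the total degree in $\tau$ of a product in $\xi_j$ or $\nu_j$, so that $n=2j+1$ or $n=2j+2$ respectively. Group the products by the smaller degree $n'$. After multiplication by $n(n+1)$, each has weight at most $2n/\binom n{n'}$, which decreases with $n$ when $n'\ge2$. The products with $2\le n'\le10$ are therefore bounded by using the weights for $n=21$ or $n=22$, together with the table and \eqref{ind}. They total less than $0.2$. In the products with $n'\ge11$ both factors are at most $4.24$, and these total less than $0.01$. The remaining products are $2\rho_0\varepsilon_{j-1}$ and $2\rho_0\rho_j$. Hence
\begin{equation}\label{nuxi}
-2.3\le(2j+1)(2j+2)\xi_j\le0.25,\qquad(2j+1)(2j+2)|\nu_j|\le1.
\end{equation}
The same bounds hold for all indices from $10$ to $j$. In particular $|\nu_i|\le0.004$ and $|\xi_i|\le0.006$ for $8\le i\le j$.

Now substitute $M_{j-i}=M_\infty+G_{j-i}$ in \eqref{rec}. By the table,
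\[
\sum_{i\le9}\big(M_\infty^{12}\nu_i+M_\infty^{22}\xi_i\big)\in[-0.127,-0.123].
\]
We also have $\sum_{i\ge10}1/((2i+1)(2i+2))<1/40$. So by \eqref{nuxi} the $M_\infty$ part of $\varepsilon_j$ lies in $[-0.14,-0.04]$. By the rank one property, the $M_\infty$ part of $\rho_j$ is at most $0.121\cdot0.14<0.017$ in size.

In the $G$ parts of $\rho_j$ and $\varepsilon_j$, the terms with $i\le7$ have $j-i\ge10-i$. They contribute at most $0.012$ and $0.006$ respectively. The sums of $|G_l^{11}|$, $|G_l^{12}|$ and $|G_l^{22}|$ over $l\le6$ are below $3.45$, $1.95$ and $1.22$. So the terms with $i\ge8$ contribute at most $0.026$ and $0.016$. Altogether $|\rho_j|\le0.055$ and $-0.162\le\varepsilon_j\le-0.018$, which proves \eqref{ind}.

Thus the series converge for $|k|<k_*$ and solve \eqref{Xi}. Since $\varepsilon_0=-bk_*\rho_0$, they have the normalization in \eqref{Phi}, and by uniqueness they represent $R$ and $E$. By \eqref{ind} the limit in \eqref{res} is negative.
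\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T2}]
The properties of $\Theta$ are in Proposition \ref{innerprop} and Lemma \ref{near1}. By \eqref{qep}, $\pi k_c/q=\pi k_*\sqrt{\alpha_w}/\ep+O(\ep)$. So Propositions \ref{main} and \ref{amp} give (i), with
\[
C_w=\frac{c_w^2}{6|f_*|\sqrt{\alpha_w}}.
\]
If $\Theta(w)\ne0$, then $\sigma\ne0$ for small $q$, and \eqref{onehump} excludes one-humped waves. Propositions \ref{return} and \ref{main} give $x_1\sim\pi k_*/q^2$. Together with \eqref{quant} and \eqref{qep}, this proves the rest of (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemmas \ref{near1} and \ref{four}, the analytic function $\Theta$ changes sign at some $w_1\in(1,4)$. Fix a small $a>0$. By Proposition \ref{main}, for all small $\ep$ the splitting has opposite signs at $w=w_1-a$ and $w=w_1+a$. It is continuous in $w$ by Lemma \ref{unst}, so it vanishes at some $w(\ep)$ in between. Since $w_1$ is an isolated zero of $\Theta$, Proposition \ref{main} also gives $w(\ep)\to w_1$. Now apply \eqref{onehump}.
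\end{proof}

\section{Conclusions and questions}\label{end}

For $w\notin\mathcal Z$, the conjecture of \cite{FW} that the ripple is nonzero holds at every speed slightly above the speed of sound. The expectation that there are no localized long waves fails for every $w>1$.

Several questions remain. For $w\in\mathcal Z$ we have only an upper bound on the ripple, and we have not excluded that it vanishes on an interval of speeds. The numerical work \cite{VSWP,FH2} suggests that $\mathcal Z$ is infinite, but we have proved only that it is nonempty. We have not classified waves with more than two humps, so we do not know whether the set of speeds with a solitary wave is countable. Finally, we have not studied the stability of any of these waves.

\end{document}
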